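# Continuity of the phase transition for long-range and scale-free percolation in dimensions $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that long-range percolation on $\mathbb Z^d$, $d\ge2$, has no infinite cluster at criticality for every summable irreducible kernel with the symmetries of the lattice. No rate of decay and no regularity is assumed. The critical points of the finite-range truncations converge to the critical point. The same holds for scale-free percolation on $\mathbb R^d$ and $\mathbb Z^d$ throughout the regime of finite degree variance, for random connection models, and for the Boolean model. In all these models, graph distances grow at most linearly. This answers two questions of Deprez and Wüthrich. We also construct, in every dimension $d\ge 2$, a marked random connection model with a discontinuous transition.

## 1. Introduction

In scale-free percolation the vertices are the points of $\mathbb Z^d$ [DHH] or of a Poisson process in $\mathbb R^d$ [DW]. They carry i.i.d. weights with $P(W>t)=t^{-\beta}$ for $t\ge1$. Two vertices $x,y$ are joined with probability $1-\exp(-\lambda W_xW_y\|x-y\|_2^{-\alpha})$. Let $\theta(\lambda)$ be the probability that a typical vertex lies in an infinite cluster.

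Deprez and Wüthrich [DW] proved that $\theta(\lambda_c)=0$ when $d<\alpha<2d<\alpha\beta$. For $d\ge2$ and $\min\{\alpha,\alpha\beta\}>2d$ they left two questions open. Is $\theta(\lambda_c)=0$? Are graph distances at most linear?

The first question is part of a general problem. Long edges can make the transition discontinuous when $d=1$ [AN], but this is not expected when $d\ge2$ [Hu]. A related problem is *truncation*: does an infinite cluster survive the removal of all sufficiently long edges?

### Previous results

Consider long-range percolation on $\mathbb Z^d$, with edge probabilities $1-e^{-\lambda J(x-y)}$.

* **Heavy tails.** Berger [Be] proved continuity and truncation when $J(z)\ge c|z|^{-s}$ for some $s<2d$. Weighted versions appear in [DHW, DW, Mö].
* **Light tails.** Kozma and Nitzan [KN] reduced the nearest-neighbour problem to a gluing inequality, which was proved in 2026 [Le, OA]; see also [BR, Go, Jo]. Using it, Pei [Pe] proved continuity for symmetric kernels with $J(e_1)>0$ and $\liminf_n n^d\sum_{|z|>n}J(z)=0$. This contains the planar result of [ARPS].
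* **Truncation.** Outside Berger's regime, this was proved for exponential decay [MS], for $J(z)=O(|z|^{-2d})$ [Bä], and for non-summable kernels [HST]. Bäumler [Bä] also obtained linear distances in the unweighted strong-decay regime.
* **Continuum models.** Continuity was known for the planar Boolean model [ATT] and for high-dimensional random connection models [HHLM].

These results leave continuity open for $J(z)\asymp|z|^{-2d}$, for general heavy-tailed kernels without a pointwise lower bound, and for scale-free percolation with $\alpha\ge2d$.

### Models

Throughout, $d\ge2$, $|\cdot|$ is the sup norm, $\Lambda_r=[-r,r]^d$ and $\Lambda_r(v)=v+\Lambda_r$. A function of $z\in\mathbb R^d$ is *symmetric* if it is invariant under permutations and sign changes of the coordinates.

The vertices of our random graph $G$ carry i.i.d. marks with law $\mu$ on a standard Borel space. Vertices at $x,y$ with marks $s,t$ are joined independently with probability $\varphi(x-y;s,t)$. The function $\varphi(z;s,t)=\varphi(z;t,s)$ is measurable and symmetric in $z$. We assume that the mean degree is finite and that one of the following holds.

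* **Continuum model.** The vertices form a Poisson process of intensity $\nu$ in $\mathbb R^d$. There are $c_0,r_0>0$ and a set $\mathcal M$ with $\mu(\mathcal M)>0$ such that $\varphi(z;s,t)\ge c_0$ for $|z|\le r_0$, $s\in\mathcal M$ and all $t$.
* **Lattice model.** The vertex set is $\mathbb Z^d$, the marks are weights $W_x\ge1$, and $\varphi(z;s,t)=1-e^{-stJ(z)}$. The kernel $J\ge0$ is finite and its support generates $\mathbb Z^d$. Here we set $\nu=1$ and read $\int dz$ as a sum.

Write $G_N$ for the subgraph of edges of length at most $N$. We need one of two hypotheses.

**(H1)** $\limsup_{N\to\infty}P(\text{no edge longer than }N\text{ has an endpoint in }\Lambda_N)>0$, where $N$ runs over the integers.

**(H2)** In the continuum, there are a function $j$ and a $\mu$-integrable function $w\ge1$ with
$$j(z)\le\varphi(z;s,t)\le w(s)w(t)j(z).\tag{1}$$
On the lattice, $EW<\infty$. Then (1) holds with $w(s)=s$ and $j=1-e^{-J}$.

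Hypothesis (H2) holds automatically in every model without marks.

### Results

An *$\eta$-dilution* of a graph deletes each vertex of mark $s$ with probability $q(s)$, where $\int q\,d\mu\le\eta$. It also deletes each edge with a fixed probability at most $\eta$. All deletions are independent.

**Theorem 1.** *Assume (H1) or (H2), and suppose that $G$ percolates. Then there are $N,L<\infty$ and $\eta>0$ such that every $\eta$-dilution of $G_N$ percolates in the slab $\mathbb R^2\times[-L,L]^{d-2}$.*

Let $P^0$ and $P^{0,v}$ be the Palm measures, under which independently marked vertices are added at the indicated points. On the lattice they equal $P$.

**Theorem 2.** *Under the same assumptions there is $C<\infty$ such that*
$$P^{0,v}\big(C|v|<\operatorname{dist}_G(0,v)<\infty\big)\to0\qquad\text{as }|v|\to\infty.$$

**Corollary 3.** *In each of the following models, $\theta$ is continuous and vanishes at the critical point, and the critical point of $G_N$ converges to that of $G$.*

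(a) *Long-range percolation on $\mathbb Z^d$, for every summable symmetric $J$ whose support generates $\mathbb Z^d$.*

(b) *Scale-free percolation on $\mathbb R^d$ or $\mathbb Z^d$ with $\alpha>d$, $\alpha\beta\ge2d$ and $(\alpha,\beta)\ne(2d,1)$.*

(c) *With the intensity as parameter: the unmarked random connection model with any symmetric integrable $\varphi$ bounded away from zero near the origin, and the Boolean model with any radius law of finite nonzero $d$-th moment.*

*In (b), if $\min\{\alpha,\alpha\beta\}>2d$ and $\lambda>\lambda_c$, then $c|v|\le\operatorname{dist}_G(0,v)\le C|v|$ with probability tending to one, given that $0$ and $v$ lie in the infinite cluster.*

For $\alpha\beta<2d$ one has $\lambda_c=0$ [DHH, DW]. We do not treat the single pair $(2d,1)$. It lies on the boundary $\alpha\beta=2d$, which [DW] excludes entirely.

Some hypothesis on the marks is necessary.

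**Proposition 4.** *For every $d\ge2$ there is a continuum model with critical intensity $1$ that percolates at intensity $1$.*

### Method

The main new step is Proposition 5. It finds scales $N$ at which edges of length at most $N$ already travel much farther than $N$. Under (H2) it follows from counting the edges of a spanning forest, and no tail estimate is needed.

We then renormalise at these scales, following Grimmett–Marstrand [GM] and Kozma–Nitzan [KN, §4]. Lemma 7 is a version of [KN, Lemma 10] that allows marks and continuous space, with constants independent of $N$. As in [Pe], contacts with a region are measured by their total weight. The one recent result we use is the gluing inequality stated in Section 4.

## 2. Standard facts

We identify a region $D$ with the set of vertices it contains, and write $G[D]$ for the induced subgraph.

**(P1) Harris's inequality.** Increasing events are positively correlated, and so are decreasing events. For this inequality and the Mecke formula in the Poisson setting, see [LP].

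**(P2) Uniqueness.** The model is ergodic and has at most one infinite cluster $\mathcal C_\infty$. This follows from [GKN] on the lattice and from [CL, Theorem 12.1] in the continuum, since our models are irreducible.

When $G$ percolates, let $x_v$ be the vertex of $\mathcal C_\infty$ nearest to $v$, with ties broken lexicographically. For each $m$ there is an a.s. finite $\rho_m\ge m$ such that:

* $x_0$ and all vertices of $\mathcal C_\infty\cap\Lambda_m$ are connected to each other inside $\Lambda_{\rho_m}$;
* every finite cluster meeting $\Lambda_m$ lies in $\Lambda_{\rho_m}$.

Thus any path from $\Lambda_m$ that leaves $\Lambda_{\rho_m}$ is connected to $x_0$ inside $\Lambda_{\rho_m}$.

**(P3) Local repair.** Let $Q$ be a cube of large integer side, and let $\kappa\in(0,1]$. In the continuum, add an independent marked Poisson process of intensity $\kappa\nu$ in $Q$, with its edges. On the lattice, open each pair in $Q$ independently with probability at least $\kappa(1-e^{-J})$. Any two given vertices of $Q$ are then joined inside $Q$, by a path of bounded length, with probability at least $c>0$. The bounds depend only on the model, $\kappa$ and the side of $Q$.

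In the continuum, use a chain of points with marks in $\mathcal M$. On the lattice, it suffices to see that the pairs with $J>0$ connect $Q$. Fix $z$ with $J(z)>0$. Taking steps that are signed permutations of $z$, each directed towards the centre of $Q$, we can bring any point within distance $|z|$ of the centre. The points there are joined by paths of bounded length, because the support of $J$ generates $\mathbb Z^d$.

**(P4) Exploring a cluster.** Reveal the set $\mathcal C$ of vertices connected to a given source in $G_N[D]$, with their marks, and suppose that it is finite. In the continuum, the remaining vertices form a Poisson process whose intensity is at most the original one. On the lattice, their weights are independent and stochastically at most $W$. Outside $D$ the law is unchanged. Unexamined pairs are joined independently with their original probabilities.

In Sections 3–8 we assume that $G$ percolates and satisfies (H1) or (H2).

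## 3. Short edges travel far

**Proposition 5.** *For every integer $K\ge 1$,*
$$\liminf_{N\to\infty}P(x_0\not\leftrightarrow\Lambda_{KN}^c\text{ in }G_N)=0.$$

*Proof under (H1).* The idea of removing all long edges at bounded cost also appears in [Bä]. Restrict to a sequence of $N$ along which the probability in (H1) is at least $c>0$. The cube $\Lambda_{KN}$ is covered by $K^d$ translates of $\Lambda_N$, so (P1) gives
$$c^{K^d}\,P(\Lambda_m\not\leftrightarrow\Lambda_{KN}^c\text{ in }G_N)\le P(\Lambda_m\not\leftrightarrow\infty).$$
By (P2), the liminf in the proposition is at most $c^{-K^d}P(\Lambda_m\not\leftrightarrow\infty)$. Let $m\to\infty$. ∎

*Proof under (H2).* Put $\tau_N=\int_{|z|>N}j(z)\,dz$, which tends to zero. We may assume that $\tau_N>0$ for all $N$, since otherwise (H1) holds.

Write $\bar w=\int w\,d\mu$. For a vertex set $S$, let $w(S)$ be the sum of $w$ over its marks. Let $\mathcal C_N(x)$ be the cluster of $x$ in $G_N$. Fix a large $M$, and call $x$ and its cluster *massive* if
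$$w(\mathcal C_N(x))>M/\tau_N.$$

*Step 1: $P(x_0\text{ is massive})\to1$ as $N\to\infty$.*

Let $\mathcal C$ be the set of vertices connected to $\Lambda_m$ in $G_N$. When $\mathcal C$ is finite, (P4) gives
$$P(\text{no edge of }G\text{ leaves }\mathcal C\mid\mathcal C)\ge e^{-c_1w(\mathcal C)\tau_N},$$
with $c_1$ depending only on the model. Indeed, in the continuum the number of outside neighbours of $\mathcal C$ is Poisson with mean at most $\nu\bar w\,w(\mathcal C)\tau_N$. On the lattice, use Jensen's inequality and the bound $J\le Cj$. Hence
$$P\big(w(\mathcal C)\le2M/\tau_N\big)\le e^{2c_1M}P(\Lambda_m\not\leftrightarrow\infty).$$
If $N\ge2\rho_m$, then $w(\mathcal C)\le w(\mathcal C_N(x_0))+w(\Lambda_{\rho_m})$. The last term is finite and does not depend on $N$. Let $N\to\infty$ and then $m\to\infty$.

*Step 2: some long edge is usually redundant.*

Call an edge $e$ of $G$, of length $r>N$, *essential* if its endpoints are massive and are not connected in $G_r-e$. The essential edges form a forest on the massive clusters, because a longest edge of a cycle cannot be essential.

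The number of essential edges inside $\Lambda_n$ is therefore at most the number of massive clusters meeting $\Lambda_n$. The latter equals
$$\sum_{x\in\Lambda_n\text{ massive}}\frac{w(x)}{w(\mathcal C_N(x)\cap\Lambda_n)}.$$
Each term is at most one. By dominated convergence, the expectation of this sum divided by the volume of $\Lambda_n$ tends to
$$\nu E^0\Big[\frac{w(0)}{w(\mathcal C_N(0))};\ 0\text{ massive}\Big]\le\frac{\nu\bar w\tau_N}{M}.$$

For $|z|>N$, let $E_z$ be the event that $0$ and $z$ are massive and are not connected in $G_{|z|}$ with the edge $\{0,z\}$ removed. This event does not depend on the state of that edge. The Mecke formula and the lower bound in (1) now give
$$\frac{\nu^2}{2}\int_{|z|>N}j(z)P^{0,z}(E_z)\,dz\le\frac{\nu\bar w\tau_N}{M}.$$
Consequently there is $z=z(N,M)$ with
$$|z|>N,\qquad P^{0,z}(E_z)\le\frac{2\bar w}{\nu M}.\tag{2}$$

*Step 3: passing from $0,z$ to $x_0,x_z$.*

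Let $D_z=\{x_0\not\leftrightarrow x_z\text{ in }G_{|z|}\}$. We claim that
$$\liminf_{|z|\to\infty}P(D_z)=0.\tag{3}$$
Take large integers $m<r<N/2$, and take $z$ from (2). Enlarge $G$ to a graph $G^+$ as follows.

* In the continuum, add vertices at $0$ and $z$, and an independent Poisson process of intensity $\nu$ in $\Lambda_m\cup\Lambda_m(z)$, with their marks and edges.
* On the lattice, open every pair with $J>0$ that lies inside $\Lambda_m$ or inside $\Lambda_m(z)$.

This graph has three properties, with constants independent of $N$, $M$ and $z$.

(a) $P(G^+\in E_z)\le C_mP^{0,z}(E_z)^{1/2}$. This is Cauchy–Schwarz, since the law of $G^+$ has a density with respect to $P^{0,z}$ whose second moment is bounded. On the lattice the density is bounded. In the continuum it is at most $2^n$, where $n$ is the number of vertices in the two cubes.

(b) Given $G$, suppose that $x_0\in\Lambda_m$ and $x_z\in\Lambda_m(z)$. By (P3), both $0\leftrightarrow x_0$ and $z\leftrightarrow x_z$ hold in $G_N^+$ with probability at least $c_m>0$.

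(c) Outside an event of probability $\epsilon_m(r)$, every new edge other than $\{0,z\}$ lies inside $\Lambda_r$ or inside $\Lambda_r(z)$. Here $\epsilon_m(r)\to0$ as $r\to\infty$, because the mean degree is finite.

Suppose that $D_z$ occurs, and that $\rho_r$ and its translate at $z$ are both less than $N/2$. Then $\Lambda_r\not\leftrightarrow\Lambda_r(z)$ in $G_{|z|}$. Indeed, no finite cluster meets both cubes, and a connection within $\mathcal C_\infty$ would join $x_0$ to $x_z$.

Suppose also that $x_0$ and $x_z$ are massive, that the connections in (b) occur, and that the new edges are as in (c). Then $0$ and $z$ are massive in $G^+$. The new edges other than $\{0,z\}$ create no connection between $\Lambda_r$ and $\Lambda_r(z)$. So $G^+\in E_z$, and we obtain
$$c_mP\big(D_z,\ x_0\in\Lambda_m,\ x_z\in\Lambda_m(z)\big)\le C_m\Big(\frac{2\bar w}{\nu M}\Big)^{1/2}+\epsilon_m(r)+2P(\rho_r\ge N/2)+2P(x_0\text{ not massive}).$$
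Let $N$, $r$, $M$ and $m$ tend to infinity, in that order. This proves (3).

*Step 4: conclusion.* By translation invariance,
$$P(x_0\not\leftrightarrow x_{3Kz}\text{ in }G_{|z|})\le3K\,P(D_z).$$
With $N=\lceil|z|\rceil$, the vertex $x_{3Kz}$ lies outside $\Lambda_{KN}$ with probability tending to one. So (3) proves the proposition. ∎

By a diagonal argument, fix integers $N_k\to\infty$ such that, with $L_k=kN_k$,
$$P(x_0\leftrightarrow\Lambda_{rL_k}^c\text{ in }G_{N_k})\to1\quad\text{for every }r>0.\tag{4}$$

## 4. The gluing inequality

We use the following result [OA, Proposition 2.1]. It is the hypergraph form of the Kozma–Nitzan inequality. The proofs in [BR, Jo] also extend to hypergraphs.

> *In a finite hypergraph, let the hyperedges be open independently with arbitrary probabilities. An open hyperedge joins all its nodes. For a node $o$ and node sets $A\neq\emptyset$ and $T$,*
> $$P(o\leftrightarrow A,\ o\leftrightarrow T)\ge P(o\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow T).$$

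**Lemma 6.** *Consider a random graph of one of the following kinds.*

(i) *The vertices are finitely many fixed points together with a Poisson process of finite total intensity. Pairs are joined independently according to a measurable connection function.*

(ii) *The vertices are finitely many fixed points with independent weights $W_x\ge1$. Pairs are joined independently with probabilities $1-e^{-J_{xy}W_xW_y}$, where $J_{xy}\in[0,\infty]$.*

*Let $\Gamma,T$ be measurable sets, and let $A$ be a nonempty set of fixed points. Then*
$$P(\Gamma\leftrightarrow T)\ge P(\Gamma\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow T).$$

*Proof.* First consider finite site–bond percolation in which the sites of $A$ are always open. We use an incidence construction, as in [OA]. Take nodes $x$ and $(x,y)$ for all sites $x\ne y$. Represent the site $x$ by the hyperedge consisting of $x$ and all $(x,y)$. Represent the bond $xy$ by the hyperedge $\{(x,y),(y,x)\}$. Finally, add a node $o$ to the hyperedges of all sites in $\Gamma$. This last operation can only increase $P(a\leftrightarrow T)$, so the inequality follows.

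For (i), let $b$ be the total intensity. Sample $n$ i.i.d. points from the normalised intensity, and keep each with probability $b/n$. Given the sample, this is site–bond percolation.

As $n\to\infty$, the conditional probability of any event converges in $L^2$ to its probability in the Poisson model. Its mean converges by Poisson approximation. Its variance tends to zero because two independent choices of kept indices are disjoint with probability at least $1-b^2/n$. So the inequality passes to the limit.

For (ii), we may assume by approximation that the weights take finitely many values $s_1<\dots<s_n$. Put $s_0=0$ and $\Delta_i=s_i-s_{i-1}$. Take nodes $x$ and $(x,i,y,l)$, and two kinds of hyperedges.

* The hyperedge $h_{x,i}$ consists of $x$ and all $(x,i',y,l)$ with $i'\le i$. It is open with probability $P(W_x=s_i\mid W_x\le s_i)$, taken to be one if undefined.
* The hyperedge $\{(x,i,y,l),(y,l,x,i)\}$ is open with probability $1-e^{-J_{xy}\Delta_i\Delta_l}$.

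The largest $s_i$ for which $h_{x,i}$ is open has the law of $W_x$. Given these values, the pairs $x,y$ are linked independently with probabilities $1-e^{-J_{xy}W_xW_y}$. Add the node $o$ as before. ∎

## 5. Extending a connection

A *boundary condition* for a bounded Borel region $D$ is a fixed finite graph $\Xi$ whose marked vertices lie outside $D$. Let $H(D,\Xi)$ consist of $\Xi$, of $G_N[D]$, and of independently sampled edges of length at most $N$ between them. Write $B^+$ for the $3N$-neighbourhood of a set $B$.

**Lemma 7.** *For every $\varepsilon\in(0,1)$ there are $\delta\in(0,1)$ and $N_0$ with the following property. Let $N\ge N_0$, and let $B,T$ be regions with $B^+\cup T\subset D$. Suppose that*
$$P(x_v\leftrightarrow T\text{ in }G_N[D])\ge1-\delta\quad\text{for all }v\in B^+\cap\mathbb Z^d.\tag{5}$$
*Let $\Xi$ be any boundary condition. Let $\Gamma$ be either a set of vertices of $\Xi$ or a subregion of $D\setminus B^+$. Then, in $H=H(D,\Xi)$,*
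$$P(\Gamma\leftrightarrow B)\ge1-\delta\quad\Longrightarrow\quad P(\Gamma\leftrightarrow T)\ge1-\varepsilon.$$

*Proof.* Put $\gamma=\varepsilon^2/192$. We will take $\delta\le\gamma$. All constants below depend only on $\varepsilon$ and the model.

*Step 1: relay vertices.* Tile space by half-open cubes of a large integer side $R$, with centres in $\mathbb Z^d$. In a tile $Q$ with centre $v$, select the vertex nearest to $v$ whose cluster in $G[Q]$ has at least $n$ vertices. For large $n$, and then large $R$, this rule selects $x_v$ with probability at least $1-\gamma$.

Set $N_0=R$. Let $U$ be the union of the tiles meeting the closed $N$-neighbourhood of $B$. The $N$-neighbourhood of $U$ lies in $B^+$, so no vertex of $\Xi$ or $\Gamma$ is adjacent to $U$.

Set aside a *reserve* inside $U$.

* In the continuum, each vertex of $U$ belongs to the reserve independently with probability $\kappa$.
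* On the lattice, write each edge inside a tile as the union of two edges, independent given the weights, with kernels $(1-\kappa)J$ and $\kappa J$. The second belongs to the reserve.

Choose $\kappa>0$ so small that the reserve of a tile is empty with probability at least $1-\gamma$. Let $\mathcal F$ be generated by the non-reserve part of $G_N[U]$, including its marks. Define the $\mathcal F$-measurable set
$$A=\{\text{non-reserve vertices }a\in U:\ P(a\leftrightarrow T\text{ in }H\mid\mathcal F)\ge1-\varepsilon/4\}.$$
Given $\mathcal F$, the graph $H$ is of a kind covered by Lemma 6. Hence
$$P(\Gamma\not\leftrightarrow T)\le\varepsilon/4+P(\Gamma\not\leftrightarrow A).\tag{6}$$

Call a tile in $U$ *good* if it meets $A$, and *bad* otherwise. Apply the selection rule to the non-reserve part of a tile. By (5), it selects a vertex connected to $T$ with probability at least $1-3\gamma$. When the tile is bad, this fails with conditional probability at least $\varepsilon/4$ given $\mathcal F$. Therefore
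$$P(Q\text{ is bad})\le12\gamma/\varepsilon=\varepsilon/16.\tag{7}$$

*Step 2: there are many possible contacts.* Let $\mathcal C$ be the set of vertices connected to $\Gamma$ in $H$ without using $U$, together with their marks. It is independent of $\mathcal F$. Put
$$h_Q=P(\text{some vertex of }Q\text{ is adjacent to }\mathcal C\mid\mathcal C),\qquad h=\sum_{Q\subset U}h_Q.$$
Let $q>0$ be the probability that all vertices of a given tile are isolated in $G$. Given $\mathcal C$, define a decreasing event $Y_Q$ for each tile.

* If $h_Q\le1/2$, it says that no vertex of $Q$ is adjacent to $\mathcal C$. Its probability is $1-h_Q\ge4^{-h_Q}$.
* If $h_Q>1/2$, it says that no vertex of $Q$ has a neighbour outside $\mathcal C$. By (P4), its probability is at least $q\ge q^{2h_Q}$.

If all the $Y_Q$ occur, then $\Gamma$ is connected only to $\mathcal C$ and its neighbours. None of these lies in $B$, since $U$ contains the $N$-neighbourhood of $B$. So (P1) gives $P(\Gamma\not\leftrightarrow B\mid\mathcal C)\ge e^{-c_2h}$ for a constant $c_2$. For every $h_0$, it follows that
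$$P(h\le h_0)\le\delta e^{c_2h_0}.\tag{8}$$

*Step 3: some contact reaches $A$.* In the continuum, split the reserve into two independent halves. Let $Z_Q$ indicate that a vertex of the first half in $Q$ is adjacent to $\mathcal C$. On the lattice, let $Z_Q$ indicate that any vertex of $Q$ is adjacent to $\mathcal C$.

Given $\mathcal C$, the $Z_Q$ are independent. Their means are $1-(1-h_Q)^{\kappa/2}$ in the continuum and $h_Q$ on the lattice. The sum $\zeta$ of these means is thus at least $\kappa h/2$. Moreover,
$$P(Q\text{ is bad},\ Z_Q=1\mid\mathcal C)\le\frac{\varepsilon}{16}P(Z_Q=1\mid\mathcal C).$$
In the continuum this follows from (7) and independence. On the lattice it follows from (7) and (P1), because goodness and $Z_Q$ are both increasing in the weights and edges.

By Chebyshev's inequality, $\sum Z_Q\ge\zeta/2$ except with conditional probability at most $4/\zeta$. By Markov's inequality, the bad tiles contribute at most $\zeta/4$ to this sum except with conditional probability at most $\varepsilon/4$. Outside these events, at least $\zeta/4$ good tiles have a contact.

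The second half of the reserve is still unused. On the lattice, the whole reserve is unused. By (P3), in each good tile with a contact it joins the contact to $A$ with probability at least $c_3>0$, independently over tiles. Combining this with (6) and (8) gives
$$P(\Gamma\not\leftrightarrow T)\le\frac\varepsilon2+\frac{8}{\kappa h_0}+(1-c_3)^{\kappa h_0/8}+\delta e^{c_2h_0}.$$
Choose $h_0$ large and then $\delta$ small. ∎

## 6. Connections inside a domain

**Lemma 8.** *Let $D\subset\mathbb R^d$ be bounded, open and connected. Let $T\subset D$ be an open cube, and let $F\subset D$ be compact. Then*
$$P(x_v\leftrightarrow L_kT\text{ in }G_{N_k}[L_kD])\to1\tag{9}$$
*uniformly over $v\in L_kF\cap\mathbb Z^d$.*

*Proof.* Write $N=N_k$ and $L=L_k$. Call $u\in D$ *linked* if (9) holds along every sequence $v_k\in\mathbb Z^d$ with $v_k/L\to u$. By passing to subsequences, it suffices to show that every point of $D$ is linked. The points of $T$ are linked.

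A *quarter-face* of $\Lambda_r(u)$ is an image of $u+\{r\}\times[0,r]^{d-1}$ under a symmetry of that cube. There are $d2^d$ of them.

*Claim. If $\Lambda_r(u)\subset D$ has a quarter-face $F'$ consisting of linked points, then $u$ is linked.*

Let $v_k/L\to u$. Fix $\varepsilon$, and take $\delta$ from Lemma 7. By compactness there is $\sigma\in(0,r/4)$ with two properties. First, $\Lambda_{r+2\sigma}(u)\subset D$. Second, for large $k$, the probability in (9) is at least $1-\delta$ for all integer points $v$ within distance $2\sigma L$ of $LF'$. Let $B$ be the $\sigma L$-neighbourhood of $LF'$.

Stop a path in $G_N$ when it first leaves $\Lambda_{rL}(v_k)$. It is then within distance $N=o(L)$ of a quarter-face of that cube. By symmetry and (P1), for large $k$,
$$P(\Lambda_m(v_k)\not\leftrightarrow B\text{ in }G_N[LD])\le P(\Lambda_m\not\leftrightarrow\Lambda_{rL}^c\text{ in }G_N)^{1/(d2^d)}.$$
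By (4), the right side is below $\delta$ for a fixed large $m$ and all large $k$. Lemma 7 now gives
$$P(\Lambda_m(v_k)\leftrightarrow LT\text{ in }G_N[LD])\ge1-\varepsilon.$$

Along a subsequence where the distance from $v_k$ to $LT$ tends to infinity, (P2) replaces $\Lambda_m(v_k)$ by $x_{v_k}$ at a cost $o(1)$. Along a subsequence where this distance is bounded, (9) follows directly from (P2), because $LT$ contains arbitrarily large cubes at bounded distance from $v_k$. This proves the claim.

Now suppose that $\Lambda_r(u_0)$ consists of linked points and that $\Lambda_{3r}(u_0)\subset D$. For every $u\in\Lambda_r(u_0\pm re_i)$, the cube $\Lambda_r(u)$ has a quarter-face inside $\Lambda_r(u_0)$. So $\Lambda_r(u_0\pm re_i)$ also consists of linked points. For small $r$, a chain of such cubes leads from $T$ to any given point of $D$. ∎

## 7. Proof of Theorem 1

Fix a small $\varepsilon>0$. Take $\delta$ from Lemma 7, and then $K$ with $(1-\delta)^K\le\varepsilon$.

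### Geometry

Tile space by the cubes $L(a+[-\frac12,\frac12)^d)$, $a\in\mathbb Z^d$. Those with $a\in2\mathbb Z^d$ are *rooms*. The cube between two neighbouring rooms is a *corridor*.

Cut each oriented corridor into $K$ slices $S_1,\dots,S_K$ of equal thickness, in the direction of travel. Its *core* is the set of its points within distance $L/4$ of its axis. The *gate* $B_t$ is the part of the core in the middle third of $S_t$.

A *step region* $D$ is the union of three pieces:

* the slices $S_t,\dots,S_K$ of a corridor entering a room;
* the room itself;
* the core of a different corridor leaving the room.

Write $B'_K$ for the last gate of the outgoing corridor.

**Lemma 9.** *There are integers $N,L$ with $N<L/(4K)$, and $\eta>0$, such that the following hold in every $\eta$-dilution of $G_N$.*

(a) *For every step region $D$, every boundary condition $\Xi$ (which is not diluted) and every $\Gamma\subset\Xi$,*
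$$P(\Gamma\leftrightarrow B_t\text{ in }H(S_t,\Xi))\ge1-\delta\ \Longrightarrow\ P(\Gamma\leftrightarrow B'_K\text{ in }H(D,\Xi))\ge1-2\varepsilon.$$

(b) *With probability at least $1-2\varepsilon$, a room is connected to the last gate of a given outgoing corridor within the room and the core of that corridor.*

*Proof.* Take $N=N_k$ and $L=L_k$. Up to translation and scaling by $L$, there are finitely many step regions. Each has a connected interior, which contains a compact neighbourhood of $B_t$.

Let $T$ be an open cube inside $B'_K$, scaling with $L$. For large $k$, Lemma 8 gives (5) with $B=B_t$. Lemma 7 then gives (a) for the undiluted graph, with $\varepsilon$ in place of $2\varepsilon$. Lemma 8, applied at the centre of the room, gives (b) in the same form. Fix such a $k$.

The hypothesis of (a) for a dilution implies the same hypothesis for the undiluted graph. Let $n$ be the number of vertices in $D$. A self-avoiding path uses at most $n$ vertices and $2n$ edges outside $\Xi$. So dilution lowers the connection probability by at most $3\eta E[n]$, uniformly in $\Xi$. The same bound applies in (b). Choose $\eta$ so that this is at most $\varepsilon$. ∎

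### The exploration

We explore the diluted graph using a first-in-first-out queue of rooms, which initially contains room $0$. To *reveal* a region means to reveal its marked vertices, its internal edges, and its edges to previously revealed regions. The unrevealed regions, and the edges touching them, always keep their original law.

Every queued room other than $0$ will have a parent. The *trail* of a room $a$ is the union of the rooms and corridors along its line of ancestors, from $0$ to $a$ inclusive. Let $\Gamma$ be the set of vertices in room $0$.

To process a room $a$, first reveal the rest of its trail. Then consider each neighbouring room $a'$ that has never been queued. The corridor from $a$ to $a'$ is still unrevealed. For its slices and gates, put
$$X_t=\{\Gamma\leftrightarrow B_t\text{ within }\operatorname{trail}(a)\cup S_1\cup\dots\cup S_t\}.$$
For $t=1,\dots,K$ in turn, do the following.

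* If the conditional probability of $X_t$, given everything revealed, is at least $1-\delta$, stop and queue $a'$ with parent $a$.
* Otherwise, reveal $S_t$.

Call $a$ *successful* if every such $a'$ is queued. We claim that, given the history before $a$ is processed,
$$P(a\text{ is successful}\mid\text{history})\ge1-6d\varepsilon.\tag{10}$$

Suppose that $a\ne0$ was queued at slice $t$. The remaining slices and the room $a$ have not been touched since then. So the hypothesis of Lemma 9(a) holds, with $\Xi$ the revealed graph on the trail of $a$. For $a=0$ we use Lemma 9(b) instead.

Fix $a'$. In both cases, with conditional probability at least $1-2\varepsilon$, there is a path from $\Gamma$ to the last gate of the corridor to $a'$, within the trail of $a$ and the core of that corridor.

This path can enter the core only from room $a$, because the rest of the trail is at distance at least $L/4>N$ from the core. It cannot jump over a gate, because gates have thickness $L/(3K)>N$. Stopping it when it first reaches each gate shows that all of $X_1,\dots,X_K$ occur.

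On the other hand, we reveal $S_t$ only when $X_t$ has conditional probability below $1-\delta$, and revealing $S_t$ determines $X_t$. So the probability that all the $X_t$ occur and $a'$ is not queued is at most $(1-\delta)^K\le\varepsilon$. A union bound over the at most $2d$ choices of $a'$ proves (10).

By the usual sequential coupling (see [GM]), there is a Bernoulli site percolation $\omega$ on the rooms, of parameter $1-6d\varepsilon$, such that every processed $\omega$-open room is successful. This has the following consequence.

> $(\ast)$ If a room $a\neq0$ is joined to $0$ by an $\omega$-open path of $n$ steps, then it is queued and its trail has at most $n$ corridors. Moreover, $\Gamma$ is connected within this trail to a vertex at distance at most $2L$ from the centre of $a$.

The first assertion follows by induction from the order of the queue. For the second, $X_t$ has positive conditional probability when $a$ is queued. So $\Gamma$ is already connected to a vertex within distance $N$ of $S_t$.

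Now run the exploration using only the rooms indexed by $2\mathbb Z^2\times\{0\}^{d-2}$. For small $\varepsilon$, room $0$ lies in an infinite $\omega$-cluster with positive probability. By $(\ast)$, the finite set $\Gamma$ is then connected to infinitely many vertices within the slab. This proves Theorem 1. ∎

## 8. Proof of Theorem 2

Let $\widetilde G$ be the following dilution of $G_N$. In the continuum, delete each vertex with probability $\eta$. On the lattice, delete each edge with probability $\eta$. Run the exploration in $\widetilde G$ using all rooms, and put $\sigma=2^{-d-3}$.

For small $\varepsilon$, the bonds with both ends $\omega$-open dominate Bernoulli bond percolation with parameter close to one [LSS]. In supercritical bond percolation, graph distances from the origin within its cluster are a.s. eventually bounded by a constant times the norm [AP]. Together with the ergodic theorem, this gives an event of positive probability on which, for all large $n$, at least a fraction $1-\sigma$ of the rooms in $\Lambda_n$ are joined to $0$ by $\omega$-open paths of at most $Cn$ steps.

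Almost surely, for all large $n$, every trail with at most $Cn$ corridors contains at most $C_1n$ vertices. In the continuum this follows from Poisson tail bounds, since there are only exponentially many possible trails.

Let $R_{m,n}(v)$ be the set of points $y\in\Lambda_n(v)$ such that $\Lambda_{3L}(y)$ contains a vertex at $\widetilde G$-distance at most $C_1n$ from $\Lambda_m(v)$. By $(\ast)$, the event
$$\Big\{\exists m:\ \liminf_{n\to\infty}\frac{\operatorname{vol}R_{m,n}(0)}{\operatorname{vol}\Lambda_n}\ge1-\sigma\Big\}$$
has positive probability. It is translation invariant, so it has probability one.

Given $\gamma>0$, we can therefore fix $m$ such that, for all large $n$ and all $v$,
$$P\big(\operatorname{vol}R_{m,n}(v)\ge(1-2\sigma)\operatorname{vol}\Lambda_n\big)\ge1-\gamma.$$
Take $n=\lceil2|v|\rceil$, so that $\Lambda_n\cap\Lambda_n(v)\supset\Lambda_{n/2}$. With probability at least $1-2\gamma$, the set $R_{m,n}(0)\cap R_{m,n}(v)$ has volume at least $2^{-d-1}\operatorname{vol}\Lambda_n$.

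On this event there are at least $cn^d$ disjoint cubes of side $8L$ with the following property. Each contains a vertex within $\widetilde G$-distance $C_1n$ of $\Lambda_m$, and a vertex within $\widetilde G$-distance $C_1n$ of $\Lambda_m(v)$.

Condition on $\widetilde G$. In the continuum, the deleted vertices form an independent Poisson process of intensity $\eta\nu$. On the lattice, each absent pair belongs to $G$ independently with probability at least $\eta(1-e^{-J})$. By (P3), with probability tending to one, the two vertices in at least one of these cubes are joined by a path of bounded length. Hence
$$\liminf_{|v|\to\infty}P\big(\operatorname{dist}_G(\Lambda_m,\Lambda_m(v))\le5C_1|v|\big)\ge1-2\gamma.$$
By (P2), such a path lies in $\mathcal C_\infty$, except with probability $o(1)$.

In the continuum, now add the vertices $0$ and $v$. In both models, choose $r\ge m$ so that the neighbours of $0$ and $v$, other than each other, lie in $\Lambda_r$ and $\Lambda_r(v)$ respectively with probability at least $1-\gamma$.

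If $0$ and $v$ are connected but not adjacent, then a neighbour of $0$ is connected in $G$ to a neighbour of $v$. By (P2), both lie in $\mathcal C_\infty$, except with probability $\gamma+o(1)$. The largest graph distance between two vertices of $\mathcal C_\infty\cap\Lambda_r$ is a.s. finite, and it has the same law as its translate at $v$. So
$$\limsup_{|v|\to\infty}P^{0,v}\big(6C_1|v|<\operatorname{dist}_G(0,v)<\infty\big)\le3\gamma.$$
The constant $C_1$ does not depend on $\gamma$, so the theorem follows. ∎

## 9. Proof of Corollary 3

**The hypotheses.** Unmarked models satisfy (H2). Scale-free percolation has finite mean degree when $\min\{\alpha,\alpha\beta\}>d$, and it satisfies (H2) when $\beta>1$.

In the remaining cases of (b), we have $\alpha>2d$ and $P(W>t)\le t^{-b}$ with $b=2d/\alpha<1$. We check (H1). For $i\in\mathbb Z^d$, let $N^{\alpha/2}Y_i$ be the total weight in $\Lambda_N(2Ni)$. With $u=tN^{\alpha/2}$, Markov's inequality gives
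$$P(Y_i>t)\le CN^dE[W\wedge u]/u\le C't^{-b}.$$
Given the vertices and weights, the probability that no edge longer than $N$ meets $\Lambda_N$ is at least
$$\exp\Big(-C\lambda Y_0\sum_iY_i(1+|i|)^{-\alpha}\Big).$$
For $a\in(d/\alpha,b)$, subadditivity of $x\mapsto x^a$ bounds the $a$-th moment of the sum uniformly in $N$. So the exponent is tight, and (H1) follows.

In the Boolean model, let $\mathcal R$ denote a typical radius. An edge longer than $N$ that meets $\Lambda_N$ has an endpoint $y$ whose radius is at least $\max\{N/2,|y|/4\}$. The expected number of such vertices is at most $8^d\nu E[\mathcal R^d;\mathcal R\ge N/2]$, which tends to zero. So (H1) holds.

**The conclusions.** Suppose that $\theta(\lambda)>0$, and take $N,\eta$ from Theorem 1. Since
$$1-e^{-(1-\eta)x}\ge(1-\eta)(1-e^{-x}),$$
the graph $G_N$ at parameter $(1-\eta)\lambda$ dominates an $\eta$-dilution of $G_N$ at parameter $\lambda$. It therefore percolates. This proves both $\theta(\lambda_c)=0$ and the convergence of the truncated critical points. In (c), delete vertices instead of edges.

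The function $\theta$ is right-continuous, being the infimum of the continuous increasing functions $P^0_\lambda(\text{the cluster of }0\text{ has at least }n\text{ vertices})$. Left-continuity above the critical point follows from uniqueness, by the argument of van den Berg and Keane [BK].

Finally, (P1) gives $P^{0,v}(0,v\in\mathcal C_\infty)\ge\theta^2$, so Theorem 2 yields the conditional upper bound on distances. The lower bound is [DW, Theorem 3.6(b2)] in the continuum and [DHW, Theorem 8(b2)] on the lattice. ∎

## 10. Proof of Proposition 4

Fix a small $a=a(d)>0$ and put $r_0=1/4$. We will choose radii with $r_1\ge1$ and $r_{j+1}\ge2r_j$. The marks are $0,1,2,\dots$, with $\mu(j)=a(2r_j)^{-d}$ for $j\ge1$ and the remaining mass at $0$.

Split the positive integers into consecutive blocks $I_3,I_4,\dots$ of sizes
$$|I_n|=\lceil a^{-1}\log(n\log^2n)\rceil.$$
Join any two vertices at distance at most $r_0$. Also join vertices with marks $i\in I_n$ and $j\in I_{n+1}$ if their distance is at most $r_j$. The mean degree is finite, because $\sum_n\mu(I_n)|I_{n+1}|<\infty$.

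**Percolation at $\nu=1$.** A vertex with mark in $I_{n-1}$ has a Poisson number of neighbours with marks in $I_n$. The mean is $a|I_n|$, and the vertices of this block are independent of the earlier blocks. So we can move from each block to the next forever with probability at least $\prod_{n\ge4}\big(1-1/(n\log^2n)\big)>0$.

**Choice of the radii.** Let $G^{(j)}$ be the subgraph spanned by the marks at most $j$. We arrange by induction that $P(\Lambda_1\leftrightarrow\Lambda_s^c\text{ in }G^{(j)})$ decays exponentially in $s$. For this purpose we take $\nu=1$ and give mark $0$ intensity one, which only enlarges the graph. The case $j=0$ follows by comparison with a subcritical branching process.

Given $G^{(j)}$, choose $s_j\ge j+1$ with
$$P(\Lambda_j\leftrightarrow\Lambda_{s_j}^c\text{ in }G^{(j)})\le2^{-j}.$$
Take $r=r_{j+1}\ge\max\{2r_j,2^js_j\}$ large, and tile space by cubes of side $r$. Call a cube *bad* if a vertex of mark $j+1$ lies within distance $2r$ of it, or if $G^{(j)}$ connects it to a point at distance more than $r$ from it.

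This event depends only on the $2r$-neighbourhood of the cube. For large $r$ its probability is at most $3^da$. A path in $G^{(j+1)}$ of diameter more than $3r$ visits only bad cubes, and successive cubes touch. For small $a$, a Peierls bound completes the induction.

**No percolation at $\nu<1$.** By Borel–Cantelli, almost surely for all large $j$, we have $\Lambda_j\not\leftrightarrow\Lambda_{s_j}^c$ in $G^{(j)}$, and $\Lambda_{2s_j}$ contains no mark larger than $j$.

For $n\ge4$, let $j=j(n)$ be the last mark of $I_{n-1}$. Consider the event that, for every $i\in I_n$, the cube $\Lambda_{r_i+s_j}$ contains no vertex of mark $i$. Its probability is
$$\exp\Big(-\nu a\sum_{i\in I_n}(1+s_j/r_i)^d\Big)=n^{-\nu+o(1)}.$$
These events are independent, so infinitely many occur.

For large such $n$, the $G^{(j)}$-clusters meeting $\Lambda_j$ are finite and contain every vertex of $\Lambda_j$. They have no neighbour with mark larger than $j$, so they are clusters of $G$. Hence all clusters of $G$ are finite. ∎
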